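\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\newcommand{\qp}{\mathbb Q_p}
\newcommand{\zp}{\mathbb Z_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\R}{\mathcal R}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbf P^1}
\newcommand{\Loc}{\mathbf F}
\newcommand{\mat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}

\title[Non-unitary Banach representations]{The $p$-adic local Langlands correspondence\\ for ${\rm GL}_2(\qp)$ without unitarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

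\begin{document}

\begin{abstract}
We extend the $p$-adic local Langlands correspondence for ${\rm GL}_2(\qp)$, for every $p$, to admissible Banach representations of Gelfand--Kirillov dimension $1$ which need not be unitary. An irreducible non-ordinary one is uniquely of the form $\Pi_\delta(V)\otimes\Sym^k$, where $V$ is a twist of an irreducible Galois representation and $\delta$ is a character. For $\dim V=2$ we determine all the triples $(V,\delta,k)$ which occur, and find two families which are not twists of unitary representations. We also show that $\dim V$ takes every positive even value.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The correspondence}
Let $p$ be any prime and $G={\rm GL}_2(\qp)$. Coefficients lie in a finite extension $L$ of $\qp$, with integers $\OO$, uniformizer $\varpi$ and residue field $\FF$. We enlarge $L$ whenever convenient, so \emph{irreducible} means absolutely (topologically) irreducible.

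Colmez, Dospinescu and Pa\v{s}k\=unas \cite[th.~1.1]{CDP} proved that Colmez's functor $\mathbf V$ is a bijection from the irreducible non-ordinary admissible \emph{unitary} Banach representations of $G$ to the irreducible $2$-dimensional representations of ${\rm Gal}(\overline{\mathbb Q}_p/\qp)$. The representation attached to $V$ has central character $\delta_V=\varepsilon^{-1}\det V$, where $\varepsilon$ is the cyclotomic character. We study what becomes of this theorem when unitarity is dropped.

Let $\Pi$ be an admissible Banach representation of $G$ with a central character. Let $\Theta$ be an open bounded lattice stable under $K={\rm GL}_2(\zp)$, and let $H_n$ be the kernel of ${\rm SL}_2(\zp)\to{\rm SL}_2(\mathbb Z/p^n)$. We call $\Pi$ \emph{small} if its Gelfand--Kirillov dimension is at most $1$. Its \emph{multiplicity} $m(\Pi)$ is then defined by
$$\dim_{\FF}(\Theta/\varpi)^{H_n}=m(\Pi)(p+1)p^{n-1}+O(1).$$
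Irreducible unitary representations are small, of multiplicity at most $2$. By \cite{DPS}, any $\Pi$ whose locally analytic vectors have an infinitesimal character is small. We call an irreducible $\Pi$ \emph{ordinary} if it is a subquotient of the continuous parabolic induction of a character, unitary or not. Let $\widehat G$ be the set of classes of irreducible, small, non-ordinary $\Pi$.

A \emph{parameter} is a triple $(V,\delta,k)$. Here $V$ is a representation of the Weil group, obtained by twisting an irreducible Galois representation of dimension $\geq2$ by a continuous character of $\qp^\times$; $\delta$ is a continuous character of $\qp^\times$; and $k\geq0$ is an integer. We write $x$ for the identity character of $\qp^\times$.

\begin{thm}\label{A}
There is an injection of $\widehat G$ into the set of parameters with the following properties.

{\rm(i)} If $\Pi$ is unitary and $V=\mathbf V(\Pi)$, its parameter is $(V,\delta_V,0)$.

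{\rm(ii)} If $\Pi$ has parameter $(V,\delta,k)$, then $(V,\delta,0)$ is the parameter of a representation $\Pi_\delta(V)$ with central character $\delta$, and
$$\Pi\cong\Pi_\delta(V)\otimes\Sym^kL^2,\qquad m(\Pi)=(k+1)\dim V.$$

{\rm(iii)} A parameter with $\dim V=2$ occurs if and only if either

$\bullet$ $V$ has infinite projective image, $\delta=\delta_V$, and $k$ is arbitrary; or

$\bullet$ $V$ has finite projective image, $\delta=\delta_Vx^h$ with $h\in\mathbb Z$, and $k=0$.
\end{thm}

\begin{cor}
The elements of $\widehat G$ of multiplicity $2$ are in bijection with the pairs $(V,h)$, where $V$ is as above and $2$-dimensional, $h\in\mathbb Z$, and $h=0$ unless $V$ has finite projective image. The twists of unitary representations are those with $h=0$.
\end{cor}

One might hope that (iii) describes all of $\widehat G$, since the bound $\dim\mathbf V(\Pi)\leq2$ is central to the unitary theory. This is false.

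\begin{thm}\label{B}
For every $n\geq1$, some parameter $(V,\delta,0)$ with $\dim V=2n$ occurs.
\end{thm}

We do not determine which parameters with $\dim V\geq3$ occur, nor whether there are irreducible admissible representations which are not small.

The theorem of \cite{CDP}, proved for $p\geq5$ in \cite{Pa}, is an input to our proof. It has since been refined to descriptions of blocks \cite{PT} and to categorical correspondences \cite{JNW,Do,DEG}. These concern representations on $\OO$-modules, so the Banach representations they describe are unitary.

\subsection{Localization}
Colmez's functor needs a $G$-invariant lattice. We use instead the $K$-module $\Pi^*$, and show that its microlocalization is a $G$-equivariant sheaf on $\PP=\PP(\qp)$. The sections over $\zp$ form a $(\varphi,\Gamma)$-module, which need not be \'etale. Obtaining $(\varphi,\Gamma)$-modules by microlocalization is an idea from the mod $p$ theory \cite{BHHMS}. In \cite{DPS,So} the size of $\Pi^*$ is controlled by an infinitesimal character. We assume none, and locate the characteristic variety by comparing multiplicities at adjacent vertices of the tree.

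\subsection{Injectivity}
The sheaf is determined by its central character, its $(\varphi,\Gamma)$-module, and a nilpotent operator which lowers Frobenius slopes by $1$. This operator vanishes in the unitary case. It accounts for the factor $\Sym^k$.

\subsection{The image}
In dimension $2$ we compare the sheaf with the unitary one by multiplying by sections of a line bundle. The finiteness of the projective image then comes from a theorem of Tsuzuki \cite{Ts}. The representations with $h\neq0$ are Banach counterparts of Colmez's change of weights for locally analytic representations \cite{C3}. For theorem~\ref{B} we modify a sum of de Rham $(\varphi,\Gamma)$-modules along $t=\log(1+T)$ and take bounded vectors, in the spirit of \cite{CD}.

\section{Equivariant sheaves}

\subsection{Preliminaries}
Put
$$\alpha=\mat p001,\quad u(b)=\mat1b01,\quad\bar u(c)=\mat10c1,\quad\sigma_a=\mat a001,\quad w=\mat0110.$$
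Let $I\subset K$ be the Iwahori subgroup stabilizing $\zp\subset\PP$. The rings $\OO_\E,\E,\E^\dagger,\R,\R^+$ in the variable $T$ are the usual ones, and $\Gamma=\zp^\times$. A $(\varphi,\Gamma)$-module $D$ over $\E$ satisfies $\varphi^*D=D$ but is not assumed \'etale. It has the usual operator $\psi$. Compactness and continuity refer to the weak topology on $\OO_\E$-lattices, and $\|\cdot\|$ is a $p$-adic norm.

We use the following facts on an \'etale $D$ with \'etale lattice $D_0$; see \cite{C1}.

$\bullet$ The $\psi$-iterates of a compact set stay in a compact set. In $D_0/\varpi^m$, the iterates of $\varphi$ tend to $0$ on a neighbourhood of $0$.

$\bullet$ $D^{\rm nr}=\bigcap\varphi^n(D)$ is finite dimensional over $L$, and $\varphi$ is bijective on it. It is zero if $D$ is irreducible of dimension $\geq2$.

$\bullet$ $D^{\psi=0}$ has no nonzero $\Gamma$-invariants.

$\bullet$ The continuous dual of $D$ is the Cartier dual $\check D$, and $\varphi$ is adjoint to $\psi$ for the pairing $\{\ ,\ \}$.

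\begin{defi}
A \emph{sheaf} is a $G$-equivariant sheaf of $L$-vector spaces on the compact open subsets of $\PP$, with a central character, satisfying two conditions. The sections $D$ over $\zp$ form a $(\varphi,\Gamma)$-module in which $u(b),\alpha,\sigma_a$ act by $(1+T)^b,\varphi,a\in\Gamma$. The group $I$ acts continuously on some $\OO_\E$-lattice of $D$.
\end{defi}

We identify a sheaf with its global sections $F=D\oplus w\varphi(D)$, equipped with the projectors $\Res_U$. We write $F_0$ for a $K$-stable lattice which is the sum of lattices over the $p+1$ residue discs. Morphisms are required to be $\E$-linear on $D$. Kernels, cokernels and continuous duals $F^\vee$ of sheaves are sheaves.

\subsection{Slopes}
\begin{lem}
Every $(\varphi,\Gamma)$-module over $\E$ is a direct sum of unramified twists of \'etale ones.
\end{lem}

\begin{proof}
There is a canonical filtration with pure graded pieces of increasing slopes \cite[ch.~14]{K2}. Let $D\to D_2$ be its last quotient, with kernel $D_1$. The slopes of $\Hom(D_2,D_1)$ are negative, so $\psi$ is topologically nilpotent on it. Hence there is a unique $\E$-linear section $f\in\Hom(D_2,D)$ with $\psi(f)=f$, and it is $\Gamma$-invariant. Then $f-\varphi(f)$ is a $\Gamma$-invariant element of $\Hom(D_2,D_1)^{\psi=0}$, so it vanishes.
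\end{proof}

For a sheaf with central character $\delta$, write $D=\bigoplus_sD_s$. On $D_s$ we have $\varphi=c_s\varphi_0$, with $\varphi_0$ \'etale and $c_s\in L$ of valuation $s+v_p(\delta(p))/2$. We take $c_{s+1}=pc_s$, and write $\psi_0$ for the operator attached to $\varphi_0$. The numbers $s$ are the \emph{slopes} of $F$. Twisting by a character of $G$ preserves them, and duality changes their sign.

\begin{lem}\label{growth}
If $\delta$ is unitary and $\lambda=\max|s|$, then $\|\alpha^n\|\leq Cp^{\lambda n}$ on $F$ for $n\geq0$.
\end{lem}

\begin{proof}
This bound holds for $\varphi^n$ and $\psi^n$ on $D$. For $y\in D$ we have
$$\alpha^nwy=\sum_{j<n}\delta(p)^j\varphi^{n-j}\bigl(w\Res_{\zp^\times}\psi^jy\bigr)+\delta(p)^nw\psi^ny.\qedhere$$
\end{proof}

The projectors $\Res_U$ are uniformly bounded, so $F$ is a module over the ring $C(\PP)$ of continuous functions. For a character $\eta$, let $C(\eta)$ be the space of continuous functions on $\qp^2-\{0\}$ which are homogeneous of degree $\eta$, and put
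$$F(\eta)=F\otimes_{C(\PP)}C(\eta).$$
Write $X,Y$ for the coordinates on $\qp^2$. The section $\eta(Y)$ over $\qp$ is invariant under $u(b),\alpha,\sigma_a$. So the sheaf $F(\eta)$ has the same $(\varphi,\Gamma)$-module as $F$, central character $\delta\eta^{-1}$, and slopes shifted by $v_p(\eta(p))/2$. Let $W_k\subset C(x^k)$ be the space of polynomials, the dual of $\Sym^kL^2$.

For $D$ \'etale and $\delta$ unitary, Colmez \cite[\S II.1]{C2} constructs a sheaf $D\boxtimes_\delta\PP$, in which $I$ preserves the \'etale lattices of $D$. Using $F\mapsto F(\eta)$ and characters of $G$, we obtain a sheaf $D\boxtimes_\delta\PP$ for every pure $D$ and every $\delta$.

\subsection{Monodromy}
For $c\in p\zp$ and $b\in\zp$, the operators $a(c)=\bar u(c)$ on $D$ satisfy
\begin{equation}\label{rel}
a(c)\varphi=\varphi a(pc),\qquad a(c)u(b)=\delta(1+bc)\,u\bigl(\tfrac b{1+bc}\bigr)\sigma_{1+bc}^{-1}\,a(c)\,\sigma_{1+bc}^{-1}.
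\end{equation}
Let $D,D'$ come from sheaves with central character $\delta$. Let $\tau$ act by $c_s$ in slope $s$. Let $\Phi,\Psi$ be the operators on $\Hom_\E(D,D')$ defined by the \'etale structures $\varphi_0$.

\begin{lem}\label{symbol}
Let $a(c):D\to D'$ be continuous $L$-linear maps satisfying \eqref{rel}. Fix $c$ and put $b_n=\tau^na(p^nc)\tau^{-n}$. There is a unique $S(c)\in\Hom_\E(D,D')^{\rm nr}$ such that $b_n-\Phi^{-n}S(c)\to0$ uniformly on compact sets. If $S(c)=0$, then $a(c)=0$.
\end{lem}

\begin{proof}
We have $b_n\varphi_0=\varphi_0b_{n+1}$. After scaling, all the $b_n$ therefore map an \'etale lattice $D_0$ into an \'etale lattice $D'_0$. Choose bases and work modulo $\varpi^m$. Let $v$ be the $T$-adic order of vectors and matrices. Then $v(\Phi S)\geq pv(S)-C$ and $v(\Psi S)\geq v(S)/p-C$, with $C$ depending on $m$.

We first show that $b=b_n$ is nearly $\OO_\E$-linear. By \eqref{rel}, $b(1+T)=A(1+T)bB$, where $A-1$ and $B-1$ raise $v$ by at least $e_n$, and $e_n\to\infty$. Suppose $e=e_n\geq2$, and put $\nu(j)=\min\{v(bz):v(z)\geq j\}$. This function is nondecreasing, and tends to $\infty$ by continuity. For $v(z)\geq j$,
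$$v(bTz-Tbz)\geq\min(\nu(j)+e,\ \nu(j+e)).$$
If $\nu(j+1)=\nu(j)<\infty$, this forces $\nu(j+e)=\nu(j)$, and by induction $\nu$ is eventually constant, which is impossible. So $\nu(j+1)\geq\nu(j)+1$, and the right side above is $\nu(j)+e$. It follows that $\nu(j)=\nu(0)+j$. Let $S_n$ be the $\OO_\E$-linear map agreeing with $b_n$ on the basis. Then $v(S_n)=\nu(0)$, and $b_n-S_n$ raises $v$ by at least $v(S_n)+e_n-1$.

Evaluating $b_n\varphi_0=\varphi_0b_{n+1}$ on the basis shows that $r_n=S_n-\Phi S_{n+1}$ satisfies
$$v(r_n)\geq v(S_n)+e_n-C.$$
Applying $\Psi$, we see that $v(S_n)$ is bounded below, so $r_n\to0$. For large $n$ the elements $S'_n=S_n-\sum_{j\geq0}\Phi^jr_{n+j}$ are defined, and satisfy $S'_n=\Phi S'_{n+1}$ and $S_n-S'_n\to0$. Thus $S=\Phi^nS'_n$ has the required property modulo $\varpi^m$. It is unique because the unramified part of a torsion module is finite. Letting $m$ vary gives $S(c)$.

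Suppose $S(c)=0$, so that $v(S_n)\to\infty$. If $S_n\neq0$ with $n$ large, then $v(S_n)=v(\Phi S_{n+1})>v(S_{n+1})$, and iterating gives a contradiction. So $b_n=0$ modulo $\varpi^m$ for large $n$. By \eqref{rel}, $b_0$ then kills every $u(i)\varphi_0^n(D_0)$ modulo $\varpi^m$. These span $D_0$, and $m$ is arbitrary.
\end{proof}

\begin{prop}\label{monodromy}
The $(\varphi,\Gamma)$-module of a sheaf carries an $\E$-linear operator $N$, with $N\varphi=p\varphi N$ and $N\sigma_a=a\sigma_aN$, such that:

{\rm(i)} The morphisms between sheaves with the same central character are the morphisms of $(\varphi,\Gamma)$-modules commuting with $N$.

{\rm(ii)} If $F$ has a single slope $s$, then $F\otimes W_k$ has $(\varphi,\Gamma)$-module $\bigoplus_{j=0}^kD(x^{-j})$ and slopes $s+k/2-j$. The operator $N$ maps the $j$-th summand bijectively to the next one, for $j<k$.
\end{prop}

\begin{proof}
Apply the lemma to $a(c)=\bar u(c)$. Uniqueness gives
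$$S(c+c')=S(c)S(c'),\quad S(c)\varphi=\varphi S(pc),\quad\sigma_aS(c)\sigma_a^{-1}=S(c/a).$$
By the last relation $S$ is continuous on $p\zp^\times$, hence everywhere. It takes values in a finite dimensional algebra, so $S(c)=\exp(cN)$ for small $c$, and $N$ satisfies the stated relations. In particular $N$ lowers slopes by $1$ and is nilpotent. The second relation extends the formula to all $c$.

For (i), let $f$ be a morphism of $(\varphi,\Gamma)$-modules and apply the lemma to $\bar u(c)f-f\bar u(c)$. It shows that $f$ commutes with $N$ if and only if it commutes with $I$. In that case the maps $gfg^{-1}$ on the discs $g\zp$ are well defined and compatible with subdivision, so they glue.

For (ii), trivialize the constant bundle $W_k$ over $\qp$ by the sections $z\mapsto u(z)P$, for $P\in W_k$. This gives the decomposition. In this frame $\bar u(c)$ acts through its action on $D$ and the cocycle $\mat{(1+cz)^{-1}}0c{1+cz}$ on $W_k$. So $b_n$ tends to $1\otimes\bar u(c)$, and $N$ is the lowering operator of $W_k$.
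\end{proof}

A sheaf with a single slope has $N=0$. It follows that the simple sheaves are the $D\boxtimes_\delta\PP$ with $D$ irreducible, and that every sheaf is an iterated extension of these. A \emph{string} is a sheaf $F\otimes W_k$ with $F$ simple. Its subsheaves are the truncations by slope, which are again strings. The dual of a string is a string.

\begin{lem}\label{quotient}
A nonzero sheaf has a quotient which is a string with the same lowest slope.
\end{lem}

\begin{proof}
Let $s$ be the lowest slope, and let $k$ be maximal with $N^kD_{s+k}=D_s$. Choose a surjection $q$ from $D_s/N^{k+1}D_{s+k+1}$ onto an irreducible module. The maps $qN^j$ on $D_{s+j}$, for $0\leq j\leq k$, extended by $0$ in the other slopes, define a surjection onto a string by proposition~\ref{monodromy}.
\end{proof}

\section{Localization}

\subsection{Statement}
Let $\mathcal M$ be the category of duals of small admissible Banach representations with a central character. Its objects are finitely generated over $\OO[[H_n]][1/p]$ for every $n$.

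\begin{defi}
A subspace $M$ of a sheaf $F$ is a \emph{polarization} if $M\cap F_0$ is compact and has open image in $F_0/\varpi^m$ for all $m$. A \emph{Hardy space} is a $G$-stable polarization.
\end{defi}

This does not depend on $F_0$. If $M'\subset M$ are polarizations, then $M/M'$ is finite dimensional, as one sees modulo $\varpi$. Pontryagin duality for the locally compact groups $F_0/\varpi^m$ shows that $M^\perp\subset F^\vee$ is a polarization and that $M^{\perp\perp}=M$.

\begin{thm}\label{loc}
There is an exact functor $\Loc$ from $\mathcal M$ to sheaves, with a natural $G$-equivariant map $M\to\Loc(M)$, such that:

{\rm(i)} The kernel of this map is finite dimensional, and its image is a Hardy space. The $(\varphi,\Gamma)$-module of $\Loc(\Pi^*)$ has dimension $m(\Pi)$.

{\rm(ii)} Let $M$ be a $G$-stable subspace of a sheaf $F$, with $M\cap F_0$ compact. Then $M\in\mathcal M$ and $\Loc(M)$ is a subsheaf of $F$. It equals $F$ if and only if $M$ is a Hardy space in $F$.
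\end{thm}

\subsection{Multiplicities}
Let $H$ be a conjugate of $H_n$, with $n\geq3$, and filter $\Lambda=\OO[[H]]$ by the powers of its maximal ideal $\mathfrak m$. Then $\gr\Lambda$ is the polynomial ring over $\FF$ on $\varpi$ and $H/H^p\cong\mathfrak{sl}_2(\mathbb F_p)$. For a homogeneous $f\in\gr\Lambda$, the microlocalization $Q_f$ is a complete filtered flat $\Lambda$-algebra, and $\gr(Q_f\otimes X)=(\gr X)[1/f]$ for finitely generated $X$ \cite[ch.~IV]{LO}.

Let $X$ be a finitely generated module of dimension $\leq1$, killed by a power of $\varpi$. Its \emph{support} is the support of $\gr X$, a finite subset of the projective plane. Let $\mu(X,H)$ be the eventual value of $\dim\gr^jX$. This number, and the contribution to it of each point of the support, are additive in $X$. If $\varpi X=0$ and $\gamma\in H$, let $\rk_\gamma X$ be the rank of $X$ over $\FF[[\gamma-1]]$, taken to be infinite if $X$ is not finitely generated over this ring. We have $\rk_{\gamma^p}=p\rk_\gamma$.

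\begin{lem}\label{mult}
Suppose $\varpi X=0$.

{\rm a)} $\dim X_{H^{p^j}}=\mu(X,H)p^j+O(1)$. In particular $\mu(X,H^p)=p\mu(X,H)$.

{\rm b)} For each linear form $f$, some submodule $X'$ has support in $\{f=0\}$, with $X/X'$ supported in $\{f\neq0\}$.

{\rm c)} $\mu(X,H)\leq\rk_\gamma X$, with equality if and only if the class of $\gamma$ in $H/H^p$ vanishes nowhere on the support.
\end{lem}

\begin{proof}
a) After extending $\FF$, some linear form acts bijectively on $\gr X$ in degrees $\geq c$. The graded ideal of the augmentation ideal $J$ of $H^{p^j}$ contains its $p^j$-th power. So $\mathfrak m^{p^j+c}X\subset JX\subset\mathfrak m^{p^j}X$.

b) The map $X\to Q_f\otimes X$ is surjective on graded pieces of large degree, so its image accounts for exactly the multiplicities on $\{f\neq0\}$. Take its kernel.

c) By b), we may assume that the class vanishes nowhere or everywhere. In the first case $\gamma-1$ is bijective on $\gr X$ in large degrees, which gives equality. In the second, $(\gamma-1)^e\mathfrak m^jX\subset\mathfrak m^{j+e+1}X$ for some $e$ and all large $j$. Hence $e\rk_\gamma X\geq(e+1)\mu(X,H)$.
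\end{proof}

\subsection{The characteristic variety}
For $z\in\PP(\mathbb F_p)$, let $\mathfrak b_z\subset\mathfrak{sl}_2(\mathbb F_p)$ be its stabilizer, and let $n_z$ span the corresponding root line. Let $\xi_z$ be the point where $\mathfrak b_z$ vanishes. Three distinct $n_z$ span $\mathfrak{sl}_2(\mathbb F_p)$, and so do $\mathfrak b_z$ and $n_y$ for $y\neq z$. This holds for $p=2$ as well.

\begin{prop}\label{support}
Let $M\in\mathcal M$, with a $K$-stable compact lattice $M_0$. For $H=H_n$, $n\geq3$, the support of $\overline M=M_0/\varpi$ is contained in $\{\xi_z\}$.
\end{prop}

\begin{proof}
Let $H'_z\subset H$ be the $p+1$ conjugates under $K$ of $H'_0=\alpha H_{n+1}\alpha^{-1}$. Reductions of commensurable lattices have the same multiplicities, and $G$ acts on $M$. Hence
\begin{equation}\label{harm}
\sum_z\mu(\overline M,H'_z)=(p+1)\mu(\overline M,H_{n+1})=(p^2+p)\mu(\overline M,H).
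\end{equation}
By lemma~\ref{mult}~b), we can filter $\overline M$ so that on the support of each graded piece $X$, every element of $\mathfrak{sl}_2(\mathbb F_p)$ vanishes everywhere or nowhere. Suppose $\mu=\mu(X,H)>0$.

There are generators $\gamma_1,\gamma_2,\gamma_3$ of $H$ such that $\gamma_1$ has class $n_z$, the classes of $\gamma_1,\gamma_2$ span $\mathfrak b_z$, and $\gamma_1,\gamma_2^p,\gamma_3^{p^2}\in H'_z$. By lemma~\ref{mult}~c),
$$\mu(X,H'_z)\leq\begin{cases}\mu&\text{if $n_z$ does not vanish on the support,}\\p\mu&\text{if $\mathfrak b_z$ does not vanish on the support,}\\p^2\mu&\text{always.}\end{cases}$$
If the support is some $\xi_z$, the sum of these bounds is $(p^2+p)\mu$. Otherwise no $\mathfrak b_z$ and at most two $n_z$ vanish, and the sum is at most $(3p-1)\mu<(p^2+p)\mu$. By \eqref{harm} the second case does not occur, and all the bounds in the first are equalities.
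\end{proof}

\subsection{Proof of theorem~\ref{loc}}
Let $H=H_3$ and $f_z=\prod_{y\neq z}n_y$. For $X$ supported in $\{\xi_z\}$, put
$$\Loc(X)=\bigoplus_z\Loc^z(X),\qquad\Loc^z(X)=Q_{f_z}\otimes X.$$
This is exact in $X$. The map $X\to\Loc(X)$ is bijective on graded pieces of large degree, so it has finite kernel and open image.

Call a module \emph{negligible} if each of its elements is killed by a power of $\mathfrak m$. The kernel and cokernel of $X\to\Loc(X)$ are negligible. By flatness of $Q_{f_z}$, we have $\Hom(Y,\Loc(X))={\rm Ext}^1(Y,\Loc(X))=0$ for negligible $Y$. These properties determine $\Loc(X)$ up to unique isomorphism, and by Shapiro's lemma they persist on open subgroups of $H$. Therefore
$$F=\Loc(M)=F_0[1/p],\qquad F_0=\varprojlim\Loc(M_0/\varpi^m)$$
depends neither on $M_0$ nor on $H$. It is exact in $M$, and $G$ acts on it by transport of structure. The group $K$ permutes the summands $F^z$.

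Put $D=\bigoplus_{z\neq\infty}F^z$. Since $n_\infty$ does not vanish at these $\xi_z$, lemma~\ref{mult}~c) shows that $D$ is a finite dimensional $\E$-vector space, with $T=u(1)-1$. By part a), its dimension is $m(\Pi)$.

We claim that
\begin{equation}\label{glue}
\alpha D=F^0,\qquad\alpha F^\infty=\textstyle\bigoplus_{z\neq0}F^z.
\end{equation}
Up to finite modules, $X=M_0/\varpi^m$ is a sum of modules $X^z$ supported at $\xi_z$. This decomposition is the same for $H_3$ and $H_4$, because the criterion of lemma~\ref{mult}~c) is unchanged on replacing $(H,\gamma)$ by $(H^p,\gamma^p)$. The equalities found in proposition~\ref{support} give $\mu(X^0,H'_0)=p^2\mu(X^0,H)$. This is the total rank over $u(p^5)$ of the $\varpi$-adic graded pieces of $X^0$. So the $H'_0$-support of $X^0$ avoids the point $\alpha\xi_\infty$. It is also $\frac p{p+1}\mu(X,H'_0)$, which is the whole multiplicity of $X$ away from that point. Hence the other $X^z$ have $H'_0$-support $\alpha\xi_\infty$. This proves \eqref{glue}.

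The projector $\Res_{\zp}$ onto $D$ along $F^\infty$ commutes with $I$, so we may put $\Res_{g\zp}=g\Res_{\zp}g^{-1}$. The $p+1$ projectors at a vertex of the tree are orthogonal with sum $1$. By \eqref{glue}, complementary discs have complementary projectors. So these projectors define an equivariant sheaf, and $D=\bigoplus_{i=0}^{p-1}u(i)\alpha D$. Thus $F$ is a sheaf in our sense.

(i) The kernel of $M_0\to F_0$ is saturated and has finite reduction, so it has finite rank. Replace $M$ by its image. The $\varpi$-torsion of $(M\cap F_0)/M_0$ is the finite kernel of $M_0/\varpi\to F_0/\varpi$. Its Tate module is therefore an $H$-stable submodule of $M_0$ of finite rank. Such a submodule dies in $F$, so it is zero. Hence $(M\cap F_0)/M_0$ is finite, and $M$ is a Hardy space.

(ii) Let $F$ be any sheaf. We claim that $n_\infty$ vanishes nowhere on the support of a compact open $H$-submodule of $F_0(\zp)/\varpi$. By additivity we may assume that $F$ is simple, and use an $I$-stable \'etale lattice $D_0$, of rank $d$.

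Let $X\subset D_0/\varpi$ be a $\psi_0$-stable $\FF[[T]]$-lattice. Let $r(n)$ be maximal with $(h-1)X\subset T^{r(n)}X$ for all $h\in H_n$. By continuity $r(n)\to\infty$. Any $z\in X$ is $\sum_{i<p}u(i)\varphi_0(z_i)$ with $z_i\in X$. For $h\in H_n$ we have $hu(i)\alpha=u(h(i))\alpha h_i$, with $h_i\in H_n$ and $h(i)\equiv i\bmod p^n$. It follows that
$$r(n)\geq\min(p^n,\ pr(n))-C.$$
So $r(n)\geq p^n-C$ for large $n$, and $\dim X_{H_n}\geq d(p^n-C)$. Parts a) and c) of lemma~\ref{mult} give the claim.

Conjugating by $K$, we see that $f_z$ vanishes nowhere on the support attached to the residue disc of $z$. The sections of $F_0/\varpi^m$ over this disc are obtained from a compact open submodule $X$ by inverting $\gamma-1$, for $\gamma$ unipotent of class $n_y$, $y\neq z$. They therefore equal $Q_{f_z}\otimes X$.

Now let $M_0=M\cap F_0$ be compact. Then $M_0/\varpi$ lies in a compact open submodule of $F_0/\varpi$, so $M\in\mathcal M$ by Nakayama's lemma. The inclusion of $M_0/\varpi^m$ extends uniquely to $\Loc(M_0/\varpi^m)\to F_0/\varpi^m$, compatibly with residue discs. The kernel is negligible, hence zero. In the limit we get an injection of sheaves $\Loc(M)\to F$. It is an isomorphism exactly when the ranks agree, that is, when each $M_0/\varpi^m$ is open. \qed

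\section{Injectivity}

\subsection{Hardy spaces and quotients}
The image of a Hardy space in a quotient sheaf is often dense. The next proposition shows that this cannot happen at an extreme slope.

\begin{prop}\label{key}
Let $M$ be a Hardy space in $F$, let $\lambda$ be the maximum of the absolute values of the slopes of $F$, and let $q:F\to F'$ be a surjection onto a string with lowest slope $-\lambda$. Then $M^\perp\cap F'^\vee$ is a Hardy space in $F'^\vee$. Consequently $q(M)$ lies in a Hardy space of $F'$.
\end{prop}

\begin{proof}
Twist so that the central character is unitary. Let $D'$ be the part of slope $-\lambda$ of $F'(\zp)$, let $D'_0$ be an \'etale lattice in it, and put $c=c_{-\lambda}$. For $z\in F'$, let $r_n(z)$ be the $D'$-component of $\Res_{\zp}(c^{-n}\alpha^nz)$. Then $\psi_0r_{n+1}=r_n$.

By lemma~\ref{growth}, the operators $c^{-n}\alpha^n$ are uniformly bounded on $F$ and $F'$. So the $r_n$ are uniformly bounded. Since $M$ has compact unit ball, the $r_n(z)$ stay in a compact set when $z\in q(M)$.

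Choose $y_m\in\check D'_0$ and integers $0=n_1\leq n_2\leq\cdots$ such that $y_1\not\equiv0\bmod\varpi$ and
$$y_{m+1}\equiv\varphi_0^{n_{m+1}-n_m}(y_m)\bmod\varpi^m,\qquad\lim_j\varphi_0^j(y_m)=0\ \text{ in }\check D'_0/\varpi^m.$$
This is possible by induction, because a high iterate of $y_m$ lifts to any given neighbourhood of $0$ modulo $\varpi^{m+1}$. The forms $z\mapsto\{y_m,r_{n_m}(z)\}$ converge uniformly on $F'_0$ to some $\ell\in F'^\vee$. On $D'_0$ it is congruent to $\{y_1,\cdot\}$ modulo $\varpi$, so $\ell(D')\neq0$. For all $j$ we have
$$\{y_m,r_{n_m}(z)\}=\{\varphi_0^jy_m,r_{n_m+j}(z)\}.$$
Letting $j$ and then $m$ tend to infinity shows that $\ell$ kills $q(M)$.

Thus $M_1=M^\perp\cap F'^\vee$ contains $\ell$. Every nonzero subsheaf of $F'$ contains $D'$, so $\ell$ lies in no proper subsheaf of $F'^\vee$. By theorem~\ref{loc}~(ii), $M_1$ is a Hardy space in $F'^\vee$. Its orthogonal contains $q(M)$.
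\end{proof}

\begin{cor}\label{unique}
If a simple sheaf $F$ has a Hardy space, it has a unique irreducible one, which has finite codimension in all the others.
\end{cor}

\begin{proof}
Let $M_1,M_2$ be Hardy spaces. If the slope is $\leq0$, the proposition applied to the sum map $F\oplus F\to F$ puts both in one Hardy space. So $M_1\cap M_2$ has finite codimension in each. For positive slope, apply this to their orthogonals.

By theorem~\ref{loc}, each nonzero subobject of $M_1$ has finite codimension. Finite dimensional continuous representations of ${\rm SL}_2(\qp)$ are sums of $W_j$. Lemma~\ref{growth} bounds the $j$ for which $W_j$ is a quotient of $M_1$, and finite generation bounds the multiplicities. So $M_1$ has a largest finite dimensional quotient, and its kernel is the required space.
\end{proof}

\begin{cor}\label{tensor}
Let $F$ be simple, and let $M$ be a Hardy space in $F\otimes W_k$. Then $F$ has a Hardy space $M'$ with $M'\otimes W_k\subset M$.
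\end{cor}

\begin{proof}
Suppose first that the slope of $F$ is $\leq0$, and argue by induction on $k$. For $k\geq1$ we have $W_k\otimes W_1=W_{k+1}\oplus W'$, with $W'$ a twist of $W_{k-1}$. By the proposition, the projection maps $M\otimes W_1$ into a Hardy space of $F\otimes W_{k+1}$. Since $\Loc$ is exact, the kernel of this map is a Hardy space in $F\otimes W'$. By induction, $M'\otimes W'\subset M\otimes W_1$ for some Hardy space $M'\subset F$. The contraction $W'\otimes W_1^*\to W_k$ is onto, so $M'\otimes W_k\subset M$.

If the slope is positive, the first case applied to $M^\perp$ gives a Hardy space $M''\subset F$ with $M\subset M''\otimes W_k$. The quotient $Q$ is finite dimensional. Take for $M'$ the kernel of $M''\to Q\otimes W_k^*$.
\end{proof}

\subsection{Proof of theorem~\ref{A} (i) and (ii)}\label{proofA}
Let $\Pi$ be irreducible, small and infinite dimensional. Then $M=\Pi^*$ is a Hardy space in $F=\Loc(M)$. We first show that $F$ is a string. Let $\lambda$ be as in proposition~\ref{key}.

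If $-\lambda$ is a slope, take $q:F\to F'$ as in lemma~\ref{quotient}. It maps $M$ to a Hardy space of $F'$, and this map is nonzero, hence injective. By exactness of $\Loc$, $q$ is an isomorphism. If $-\lambda$ is not a slope of $F$, it is one of $F^\vee$. Then lemma~\ref{quotient} and proposition~\ref{key}, applied to $M^\perp$, give a string in $F$ which meets $M$ nontrivially. It contains $M$, so it equals $F$.

Write $F=(\check D\boxtimes_{\delta^{-1}}\PP)\otimes W_k$ with $D$ irreducible. By proposition~\ref{monodromy}, $F$ determines $(D,\delta,k)$. By corollary~\ref{tensor}, $M=M'\otimes W_k$ for a Hardy space $M'$ in $\check D\boxtimes_{\delta^{-1}}\PP$. This $M'$ is irreducible, so it depends only on $(D,\delta)$ by corollary~\ref{unique}.

For $D$ of dimension $1$, the sheaf contains the Hardy space of measures on $\PP$, dual to a continuous principal series \cite[\S II.1]{C2}, and all principal series arise in this way. The tensor product of a principal series with $W_k^*$ is filtered by principal series. So $\Pi$ is ordinary if $\dim D=1$, and the converse holds by exactness of $\Loc$. Finite dimensional irreducible representations are also ordinary.

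For $\Pi\in\widehat G$, let $V$ correspond to $D$ under Fontaine's equivalence, extended to twists. We attach to $\Pi$ the parameter $(V,\delta,k)$, and let $\Pi_\delta(V)$ be the dual of $M'$. This proves injectivity and (ii).

For (i), recall the unitary theory (\cite[ch.~II]{C2}, \cite[ch.~III]{CD}, \cite[\S\S3.1, 3.2]{CDP}). Let $D$ be \'etale, irreducible and $2$-dimensional, and put $\delta_D=\varepsilon^{-1}\det D$. Then
\begin{equation}\label{unitary}
M(D)=\{z\in D\boxtimes_{\delta_D}\PP:\ \text{the $\Res_{\zp}\alpha^nz$, $n\geq0$, stay in a compact set}\}
\end{equation}
is an irreducible Hardy space, usually written $D^\natural\boxtimes\PP$. It is dual to the unitary representation attached to $\check D$, and by \cite{CDP} every irreducible non-ordinary unitary representation is obtained in this way. Theorem~\ref{loc}~(ii) now gives (i). \qed

\begin{cor}\label{zero}
Let $D$ be irreducible of dimension $\geq2$. If $D\boxtimes_\delta\PP$ has slope $0$ and has a Hardy space, then $\dim D=2$ and $\delta=\delta_D$.
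\end{cor}

\begin{proof}
Twist so that $\delta$ is unitary. By lemma~\ref{growth} and the Cartan decomposition, $G$ acts boundedly. So the irreducible Hardy space is dual to a unitary element of $\widehat G$, and (i) applies.
\end{proof}

\section{The image}

\subsection{Proof of theorem~\ref{A} (iii)}
After twisting, let $D$ be \'etale, irreducible and $2$-dimensional, with Galois representation $\rho$. Put $F=D\boxtimes_{\delta_D}\PP$ and $M=M(D)$. The simple sheaves with module $D$ are the $F(\eta)$.

We use two more facts. Let $(y_n)$ be a sequence in a compact subset of $D$, with $\psi y_{n+1}=y_n$. Then $y_n=\Res_{\zp}\alpha^nz$ for some $z\in M$ \cite[ch.~III]{CD}, and the $y_n$ lie in the overconvergent module $D^\dagger$ \cite[\S II.7]{C1}.

Let $\partial$ be multiplication by the coordinate function of $\zp$, on any \'etale $(\varphi,\Gamma)$-module. On $u(i)\varphi^n(D_0)$ it is congruent to $i$ modulo $p^n$. It is therefore a connection over the derivation $(1+T)\frac d{dT}$, compatible with tensor products, and it satisfies $\partial\varphi=p\varphi\partial$ and $\partial\sigma_a=a\sigma_a\partial$.

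\begin{prop}\label{necessary}
If $\eta\neq1$ and $F(\eta)$ has a Hardy space $M'$, then $\eta\in x^{\mathbb Z}$ and $\rho$ has finite projective image.
\end{prop}

\begin{proof}
By corollary~\ref{zero} and duality, we may assume that the slope is negative. Then $\theta=\eta^{-1}$ tends to $0$ at $0$, so $\theta(Y)$ extends by zero to an element of $C(\theta)$. Consider the multiplication $C(\theta)\times F(\eta)\to F$.

By lemma~\ref{growth}, applied after a twist, the powers of $\alpha$ are bounded on $F(\eta)$. So for $z\in M'$ the elements $\Res_{\zp}\alpha^n(\theta(Y)z)=\Res_{\zp}\alpha^nz$ stay in a compact set. By \eqref{unitary}, $\theta(Y)M'\subset M$. Thus
$$\{f\in C(\theta):fM'\subset M\}$$
is a closed $G$-stable subspace containing $\theta(Y)$.

The representation $C(\theta)$ is irreducible unless $\theta=x^h$ with $h\geq0$ \cite{Sch,AH}. Suppose it is irreducible. Then $\{z\in M:C(\PP)z\subset M\}$ is a nonzero closed $G$-stable subspace, so it is $M$. It follows that $M\cap D_0$ is a free $\OO[[T]]$-module of rank $2$ spanning $D_0$, stable under $\varphi$ and $\psi$. It is then an \'etale $\varphi$-module over $\OO[[T]]$. So $\rho$ is trivial on the inertia group of $\qp(\mu_{p^\infty})$, which is the closed commutator subgroup of the Galois group. This contradicts irreducibility.

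Hence $\theta=x^h$ with $h\geq1$, and $W_hM'\subset M$. Multiplying by $Y^h$ and $XY^{h-1}$, we find $y\neq0$ with $y,\partial y\in D^\dagger$. The space $\{y\in D^\dagger:\partial y\in D^\dagger\}$ is stable under $\E^\dagger$, $\varphi$ and $\Gamma$, so it is all of $D^\dagger$.

Tsuzuki's theorem \cite{Ts} states that an \'etale $\varphi$-module over $\E^\dagger$ with a compatible connection corresponds to a representation with finite image of inertia. So the image of $\rho$ has finite commutator subgroup, and each of its elements has a centralizer of finite index. Finitely many of these elements span the matrix algebra. Hence the scalars have finite index in the image.
\end{proof}

For $h\geq0$ put
$$M_h=\{z\in F(x^{-h}):W_hz\subset M\}.$$
This is the intersection of $M\otimes W_h^*$ with the simple subsheaf $F(x^{-h})$ of $F\otimes W_h^*$. By theorem~\ref{loc}~(ii), it is a Hardy space as soon as it is nonzero.

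\begin{prop}\label{sufficient}
If $\rho$ has finite projective image, then $M_h\neq0$ for all $h\geq0$.
\end{prop}

\begin{proof}
After a twist, $\rho$ factors through a finite group. Let $A$ be the \'etale $(\varphi,\Gamma)$-module of the algebra of $\zp$-valued functions on this group. It is a ring, on which $\varphi$ lifts the $p$-th power map and $\partial$ is a derivation. The module $D$ is a direct summand of $A\otimes L$.

Let $a\in A$ have reduction integral over $\mathbb F_p[[T]]$. Then $a$ is integral over $\zp[[T]]$ modulo each $p^m$, so its powers stay in a compact set. Since $a^{p^{m+1}}\equiv\varphi(a^{p^m})\bmod p^{m+1}$, we may define
$$y_n=\lim_m\psi^{m-n}(a^{p^m}),\qquad y'_n=p^{-n}\partial y_n=\lim_m\psi^{m-n}(a^{p^m-1}\partial a).$$
Both sequences are $\psi$-compatible and stay in a compact set. As $y_0\equiv a\bmod p$, the elements $y_0$ span $A\otimes L$ over $\E$. Choose $a$ so that $y_0$ has nonzero component in $D$.

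The $D$-components of the two sequences come from elements $z\neq0$ and $z'$ of $M$. The section $Xz-Yz'$ of $F(x)$ vanishes on $\qp$. A section supported at $\infty$ lies in $wD^{\rm nr}=0$, so $Xz=Yz'$. Hence $z/Y$ and $z'/X$ glue to a nonzero element of $M_1$.

Choose a basis $\ell,\ell'$ of $W_1$ such that $\ell$ has no zero on $\qp^2-\{0\}$, which is possible for $L\neq\qp$. Put $f=\ell'/\ell\in C(\PP)$. Multiplication by $\ell$ is a topological isomorphism $F(x^{-1})\to F$. So $\ell M_1=\{z\in M:fz\in M\}$ is a polarization, and has finite codimension in $M$. By induction on $h$, so does
$$\ell^hM_h=\{z\in M:f^iz\in M\text{ for }0\leq i\leq h\}.\qedhere$$
\end{proof}

These two propositions, applied to $D$ and $\check D$, prove (iii) for $k=0$ by duality and corollary~\ref{unique}. It remains to decide when the tensor product with $W_k$, $k\geq1$, is irreducible.

Suppose the projective image is infinite. A proper nonzero subsheaf of $F\otimes W_k$ is a string $F'\otimes W_j$, where $F'$ has negative slope and its module is a twist of $D$. It has no Hardy space, by corollary~\ref{tensor} and proposition~\ref{necessary}. So every nonzero subobject of $M\otimes W_k$ has finite codimension. A nonzero finite dimensional quotient $Q$ would give a nonzero map $M\to Q\otimes W_k^*$, which is impossible. Hence $M\otimes W_k$ is irreducible.

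Suppose the projective image is finite. The Hardy space $M_h\otimes W_k^*$ meets the proper subsheaf $F(x^{-h-k})$ in its Hardy space $M_{h+k}$. By exactness of $\Loc$, its image in the quotient sheaf is a Hardy space too. So $M_h^\perp\otimes W_k$ also meets a proper subsheaf in an infinite dimensional space. Both properties pass to subspaces of finite codimension, and an irreducible Hardy space meets no proper subsheaf nontrivially. So no parameter with $k\geq1$ occurs. \qed

\subsection{Proof of theorem~\ref{B}}
Fix an open subgroup $\Gamma'\cong\zp$ of $\Gamma$, with generator $\gamma$, and write $\R(\Gamma')$, etc., for the rings in the variable $\gamma-1$. Let $\nabla$ be the infinitesimal action of $\Gamma$. We use the following results.

(a) For a $(\varphi,\Gamma)$-module $\Delta$ over $\R$, the module $\Delta^{\psi=0}$ is finite free over $\R(\Gamma')$, and has a basis in $(1-\varphi)\Delta^{\psi=1}$ \cite[\S\S3.1, 4.3]{KPX}. For $D$ \'etale, $D^{\dagger,\psi=0}$ is finite free over $\E^\dagger(\Gamma')$, and gives $D^{\psi=0}$ and $D_{\rm rig}^{\psi=0}$ by extension of scalars. Moreover $D^{\psi=1}$ spans $D_{\rm rig}^{\psi=1}$ over $\R^+(\Gamma')$ \cite[\S V.1]{C2}.

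(b) For $D$ as in \eqref{unitary}, $G$ acts continuously on a sheaf $D_{\rm rig}\boxtimes\PP$. This contains a closed, $G$-stable, $\R^+(\Gamma')$-stable Fr\'echet subspace $M(D)^{\rm an}\supset M(D)$, the dual of the locally analytic vectors \cite[ch.~VI]{CD}.

(c) A supercuspidal representation gives a family $(D_{\mathcal L})_{\mathcal L\in\PP(L)}$ of irreducible, pairwise non-isomorphic, \'etale de Rham modules of dimension $2$, with consecutive Hodge--Tate weights and the same $\delta=\delta_{D_{\mathcal L}}$. With a suitable normalization, $tN_{\rm rig}\subset D_{\mathcal L,\rm rig}\subset N_{\rm rig}$ for one irreducible module $N_{\rm rig}$ with $\nabla N_{\rm rig}\subset tN_{\rm rig}$. Each $N_{\rm rig}/D_{\mathcal L,\rm rig}$ has rank $1$ over $\R/t$, and any two $D_{\mathcal L,\rm rig}$ span $N_{\rm rig}$ \cite{Be}. The involutions $w$ of the modules $D_{\mathcal L,\rm rig}^{\psi=0}$ all agree on $(tN_{\rm rig})^{\psi=0}$; see \cite[\S VI.6]{C2}, \cite{C3} and \cite[\S8]{DL}.

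\subsubsection{A module of slope $1/2n$}
Choose $n+1$ distinct members $D_{(0)},\dots,D_{(n)}$ of the family, and write $\Delta_i=D_{(i),\rm rig}$. Put
$$\Delta^+=\bigoplus_{i=1}^n\Delta_i,\qquad\Delta=\Bigl\{(y_i)\in\Delta^+:\sum y_i\in\Delta_0\Bigr\}.$$
Then $\Delta$ has rank $2n$ and degree $v_p(\det\varphi)=1$.

A nonzero submodule $\Delta'\subset\Delta$ has integral degree, since $\Delta'[1/t]$ is a sum of copies of $N_{\rm rig}[1/t]$. This degree is $\geq0$, since $\Delta^+$ is \'etale. If it were $0$, then $\Delta'$ would be \'etale and would contain some $\Delta_i$, which is impossible as $\Delta_i\not\subset\Delta_0$. So submodules of smaller rank have slope $>1/2n$.

By Kedlaya's slope theorem \cite{K1}, $\Delta=\R\otimes D^\dagger$ for an irreducible $(\varphi,\Gamma)$-module $D$ over $\E$, of dimension $2n$. On it $\varphi=c\varphi_0$, with $\varphi_0$ \'etale and $v_p(c)=1/2n$. By corollary~\ref{unique}, it suffices to find a Hardy space in $D\boxtimes_\delta\PP$.

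\subsubsection{The sheaf}
Fix a basis of $D^\dagger$ spanning an \'etale lattice. Let $|\cdot|_r$ be the resulting norm on the circle $v_p(T)=r$, and $|\cdot|_0$ the $p$-adic norm. As in \cite{CD}, for $y\in\Delta$ we have
\begin{equation}\label{crit}
y\in D^\dagger\iff\{\psi_0^j(u(-i)y):j\geq0,\ i\in\zp\}\text{ is bounded in }\Delta.
\end{equation}
The direct implication is the standard bound for $\psi$ on overconvergent modules \cite[\S II.7]{C1}. Conversely, $y=\sum_{i<p^j}u(i)\varphi_0^j\psi_0^j(u(-i)y)$. The matrix $P$ of $\varphi_0$ satisfies $|P|_s\leq p^{Cs}$ for small $s$, so the matrices of the $\varphi_0^j$ are uniformly bounded at $r/p^j$. Hence $|y|_{r/p^j}$ is bounded, and $y\in D^\dagger$.

The involution $w$ of $(\Delta^+)^{\psi=0}$ preserves $\Delta^{\psi=0}$. Indeed, let $y_0=\sum y_i\in\Delta_0$. We have $w\nabla=(\kappa-\nabla)w$, where $\kappa$ is the derivative of $\delta$. By (c), $\kappa-\nabla$ kills $wy_0-\sum wy_i$, and this operator is injective on $N_{\rm rig}^{\psi=0}$ by (a).

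It also preserves $D^{\dagger,\psi=0}$. This follows from \eqref{crit}, the compactness of $I$, and the formula
$$\psi^j(u(-1/i)wy)=\mat{-1/i}0{p^j}i\,\psi^j(u(-i)y)\qquad(i\in\zp^\times,\ j\geq1).$$
Being semilinear for $\Gamma'$, it extends continuously to $D^{\psi=0}$ by (a).

The action of $G$ on pairs $(\Res_{\zp}z,\Res_{\zp}wz)$ is given by finite formulas in $u(b),\sigma_a,\varphi,\psi$ and this involution \cite[\S II.1]{C2}. So the sections of $\Delta^+\boxtimes\PP$ with both components in $D^\dagger$ form a $G$-stable subspace $F^\dagger$. By density, the action extends to the space $F$ of compatible pairs in $D$. The action of $\bar u(b)$ is continuous in $b\in p\zp^\times$, by conjugation under $\Gamma$, hence continuous in $b\in p\zp$. So $F$ is a sheaf, and $F=D\boxtimes_\delta\PP$ by proposition~\ref{monodromy}. Put
$$M=F^\dagger\cap\bigoplus_{i=1}^nM(D_{(i)})^{\rm an}.$$
By theorem~\ref{loc}~(ii), we need only show that $M$ has compact unit ball and is nonzero.

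\subsubsection{Compactness}
Let $E$ be the space of elements of $\bigoplus M(D_{(i)})^{\rm an}$ with both components in $\Delta$. In our basis it is a closed Fr\'echet subspace of $\R^{4n}$. By Baire's theorem, its elements converge on a fixed annulus $0<v_p(T)\leq r$. It is closed in the space of functions on this annulus, and also in that for $0<v_p(T)\leq r/2$. By the open mapping theorem,
$$|z|_r\leq C\max(|z|_s,|z|_{r/2})\qquad(z\in E)$$
for some $0<s\leq r/2$.

For $z\in M$, the function $s\mapsto\log|z|_s$ is convex on $[0,r]$, so this inequality gives $|z|_r\leq C'|z|_0$. The unit ball of $M$ consists of the elements of $E$ with integral coefficients. It is thus contained in the set of Laurent series with $|z|_0\leq1$ and $|z|_r\leq C'$. That set is compact for coefficientwise convergence. On it, this topology agrees with the weak topology and with the topology of $\R^{4n}$. As $E$ is closed, the unit ball of $M$ is compact.

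\subsubsection{Nonvanishing}
For any $A\in{\rm GL}_d(\R)$ there is a nonzero $v\in(\R^+)^d$ with $Av\in(\E^\dagger)^d$. Indeed, choose a matrix $B$ of Laurent polynomials with $|BA-1|_r<1$, for some small $r$. Birkhoff factorization \cite[\S6]{K1} gives $BA=A_-A_+$, with $A_-\in{\rm GL}_d(\E^\dagger)$ and $A_+$ over $\R^+$. Units of $\R$ lie in $\E^\dagger$, so $\det A_+\in\E^\dagger$. Any column of the adjugate of $A_+$ will do.

Apply this over $\R(\Gamma')$ to the two bases of $\Delta^{\psi=0}$ in (a). We obtain $y\in\Delta^{\psi=1}$ with $0\neq\Res_{\zp^\times}y\in D^\dagger$. Each element of $D_{(i)}^{\psi=1}$ is the restriction of an $\alpha$-invariant element of $M(D_{(i)})$. By (a) and (b), there is therefore an $\alpha$-invariant $z\in\bigoplus M(D_{(i)})^{\rm an}$ with $\Res_{\zp}z=y$.

The other component $y'=\Res_{\zp}wz\in\Delta^+$ is an eigenvector of $\psi$ for a unit eigenvalue, and $\Res_{\zp^\times}y'\in D^\dagger$. Its class in $\Delta^+/\Delta$ is thus an eigenvector of $\varphi$. This quotient is killed by $t$, so the class is determined by its value at the primitive $p^m$-th roots of unity, for one large $m$. Hence it is killed by a nonzero polynomial in $\gamma$. Apply this polynomial to $wz$. By (a), $z$ stays nonzero, and now $y,y'\in\Delta$.

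Finally, let $y''\in\{y,y'\}$, with $\psi y''=\beta y''$ and $|\beta|=1$. For $i\in\zp^\times$ and $l<j$ we have
$$\psi_0^jy''=(c\beta)^jy'',\qquad\psi_0^j(u(-p^li)y'')=(c\beta)^l\,\psi_0^{j-l}\bigl(u(-i)\Res_{\zp^\times}y''\bigr).$$
Since $|c|<1$, \eqref{crit} shows that $y''\in D^\dagger$. So $z$ is a nonzero element of $M$, which proves theorem~\ref{B}. \qed

\end{document}
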